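\documentclass[11pt,a4paper]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\chim}{\chi_{\mathrm{mix}}}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\rank}{rank}

\title{The Oriented Chromatic Number for Maximum Degree $\Delta$\\ is $\Delta^{o(1)}\,2^{\Delta/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The edges of a graph have been given directions, and we must colour the vertices so that the direction of every edge can be read from the colours of its two ends. Let $\chi_o(\Delta)$ be the number of colours needed, in the worst case, when the maximum degree is $\Delta$. Kostochka, Sopena and Zhu proved in 1997 that $2^{\Delta/2}\le\chi_o(\Delta)\le 2\Delta^2 2^{\Delta}$. To our knowledge, later work has improved only the factor in front of $2^\Delta$.

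We prove that $\chi_o(\Delta)\le 2^{\Delta/2+O(\sqrt{\log\Delta})}$, so the lower bound is correct up to a factor $\Delta^{o(1)}$. We also determine the exponential growth rate for coloured mixed graphs of bounded degree, and the maximum oriented chromatic number of $K_t$-minor-free graphs up to a factor polynomial in $t$.

The proofs adapt a method that Hajiaghayi, Kowalski, Krysta and Olkowski used to build low-entropy orders for secretary problems: reduce the dimension, find a short list that serves all positive events, and lift it back. Our lists consist of matrices, and the lifting is a basis exchange.
\end{abstract}

\section{Introduction}

An adversary chooses a graph of maximum degree $\Delta$ and directs its edges. We must colour the vertices so that adjacent vertices get different colours and all edges between any two colour classes point the same way. This is an \emph{oriented colouring}, a notion that goes back to Courcelle~\cite{Cou}. Equivalently, it is a homomorphism to a tournament whose vertices are the colours. The least possible number of colours is the \emph{oriented chromatic number}; see the survey of Sopena~\cite{Sop16}. It is bounded in terms of $\Delta$ alone, and we write $\chi_o(\Delta)$ for its largest value. One of the first questions studied in the area was:

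\begin{center}
\emph{How fast does $\chi_o(\Delta)$ grow?}
\end{center}

Sopena~\cite{Sop97} proved $\chi_o(\Delta)=O(\Delta4^\Delta)$. Kostochka, Sopena and Zhu~\cite{KSZ} proved
\[
2^{\Delta/2}\ \le\ \chi_o(\Delta)\ \le\ 2\Delta^2\,2^{\Delta}.
\]
The best upper bound we are aware of, due to Clow and Stacho~\cite{CS}, improves the leading constant. These upper bounds colour the vertices one at a time. The last vertex then has to satisfy $\Delta$ constraints by itself, which explains the factor $2^\Delta$. The lower bound counts only $\Delta/2$ constraints per vertex.

We show that the lower bound has the right exponential order and the right polynomial order. Our starting point is the work of Hajiaghayi, Kowalski, Krysta and Olkowski~\cite{HKKO} on secretary problems. Following Kesselheim, Kleinberg and Niazadeh~\cite{KKN}, they hash a large universe to a small one. There they retain only the \emph{positive events} on which their algorithm succeeds. If there are $q$ such events, each of constant probability, then $O(\log q)$ permutations serve all of them. Specifying one of these permutations takes only about $\log\log q$ bits. In our setting, this economy lets every vertex carry its own generic-looking matrix as a small part of its colour.

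\subsection{Preliminaries}

\noindent\textbf{Notation.}
Graphs are finite and simple, $d(u)$ is the degree of $u$, and $\log$ has base $2$. We write $[n]=\{1,\dots,n\}$. The \emph{density} $\dens(G)$ is the maximum of $|E(H)|/|V(H)|$ over the nonempty subgraphs $H$ of $G$. A proper colouring is \emph{acyclic} if any two classes induce a forest, and is a \emph{star colouring} if any two classes induce a forest of stars. For a matrix $A$, we write $A[c]$ for its row with index $c$, and $A^{[j]}$ for the matrix formed by its first $j$ columns.

\medskip\noindent\textbf{Problems.}
In an \emph{$(m,n)$-mixed graph}~\cite{NR}, every edge is either undirected with one of $m$ colours, or directed with one of $n$ colours. Put $p=m+2n$ and assume $p\ge2$. An ordered pair of adjacent vertices has one of $p$ \emph{types}, denoted $b(u,v)\in\Z_p$, and $b(u,v)$ determines $b(v,u)$. Let $\chim(G)$ be the least number of colours in a proper colouring $\lambda$ for which $b(u,v)$ is a function of $(\lambda(u),\lambda(v))$.

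Oriented graphs are the case $(m,n)=(0,1)$. There we write $\chi_o(G)$, and we put $b(u,v)=1$ if the edge points from $u$ to $v$ and $b(u,v)=0$ otherwise. Since $b(u,v)\ne b(v,u)$, any colouring from which $b$ can be decoded is automatically proper.

\medskip\noindent\textbf{Tools.}
Besides the Chernoff and Hoeffding bounds, we use the following results.
\begin{itemize}
\item[(T1)] \emph{Local lemma}~\cite{EL}. Suppose that finitely many events each have probability at most $\varepsilon$, and each is mutually independent of all but at most $D$ others. If $e\varepsilon(D+1)\le1$, then with positive probability none occurs.
\item[(T2)] \emph{Hanson--Wright inequality}~\cite{RV}. There is an absolute constant $c>0$ such that, for a vector $\xi$ of independent uniform signs, a real symmetric matrix $Q$ with zero diagonal, and $t>0$,
\[
\Pr\big[|\xi^{\top}Q\xi|>t\big]\le 2\exp\big(-c\min\{t^2/\|Q\|_F^2,\ t/\|Q\|\}\big).
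\]
Here $\|Q\|_F$ is the Frobenius norm and $\|Q\|$ is the operator norm.
\item[(T3)] \emph{Matroid partition}~\cite{EF}. Suppose that matroids on a set $E$ have rank functions $r_i$ with $\sum_i r_i(Y)\ge|Y|$ for all $Y\subseteq E$. Then $E$ is a disjoint union of sets $I_i$, with $I_i$ independent in the $i$th matroid.
\item[(T4)] The edges of $G$ can be assigned to their ends so that each vertex receives at most $\lceil\dens(G)\rceil$ edges~\cite{Hak}.
\item[(T5)] A graph with an acyclic $a$-colouring has a star colouring with at most $2a^2$ colours~\cite{ACKKR}.
\end{itemize}

\section{Our results and techniques}

We store a vector $x_u$ in the colour of each vertex $u$. The type of an edge $uv$ is the sum of a linear form in $x_u$ and a linear form in $x_v$. With $\lceil\Delta/2\rceil$ coordinates per vertex, there are at least as many unknowns as edges. The difficulty is that this linear system is global and arbitrarily large. It must have full row rank, and yet the coefficients of each equation must be computable from the two colours alone.

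\subsection{Oriented graphs of bounded degree}

\paragraph{Main contribution.}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every $\Delta\ge2$,
\[
2^{\Delta/2}\ \le\ \chi_o(\Delta)\ \le\ 2^{\Delta/2+C\sqrt{\log\Delta}}.
\]
Moreover, a single tournament with $\chi_o(\Delta)$ vertices admits a homomorphism from every oriented graph of maximum degree at most $\Delta$.
\end{theorem}

The upper bound is proved in Section~\ref{sec:main}. The lower bound is that of~\cite{KSZ}, and we recall a proof in Section~\ref{sec:lower}.

\paragraph{Optimality and comparison with previous results.}
The ratio of the upper bound to the lower bound drops from $\Theta(\Delta^22^{\Delta/2})$ to $\Delta^{o(1)}$. We do not know whether it can be made constant.

For large degrees, Theorem~\ref{thm:main} also improves bounds that were proved for special graphs. Gunderson and Nir~\cite{GN} obtained $O(e^{d/2})$ for random orientations of random $d$-regular graphs. For the worst orientation of the $d$-dimensional hypercube, Wood~\cite{Wood} obtained the bounds $\Omega(2^{d/2})$ and $O(d\,2^{d/2})$. In both cases the upper bound is now $d^{o(1)}2^{d/2}$.

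\paragraph{Technical contributions.}
The first three steps follow the scheme of~\cite{HKKO}, with different objects in each step.

\smallskip\noindent\textbf{1. Dimension reduction.} Every vertex gets a \emph{name} from a set whose size depends only on $\Delta$. Nearby vertices get different names.

\smallskip\noindent\textbf{2. Positive events} (Section~\ref{sec:events}). The linear forms used by a vertex are the rows of a matrix indexed by names. A positive event says that this matrix completes a given partial basis. There are $2^{O(\Delta^2)}$ such events, so a list of $O(\Delta^2)$ matrices serves all of them. The position of a vertex's matrix in the list is its \emph{seed}.

\smallskip\noindent\textbf{3. Lifting} (Section~\ref{sec:lift}). We start from an invertible system and substitute matrices from the list, one vertex at a time. However large the graph is, its whole effect on one substitution is a single positive event. This already gives $O(\Delta^42^{\Delta/2})$ colours.

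\smallskip\noindent\textbf{4. Removing the cost of names and seeds} (Section~\ref{sec:main}). We make most names encode edge directions, so that their bits are not wasted. We also confine long seeds to a sparse set of vertices. The other vertices need only a weaker positive event. It fails so rarely that a list of polylogarithmic length suffices.

\subsection{Mixed graphs and other sparse classes}

Steps 1--3 work for any number of types, and they do not require bounded degree.

\begin{theorem}\label{thm:general}
Let $G$ be an $(m,n)$-mixed graph and let $p=m+2n\ge2$.
\begin{enumerate}
\item[(i)] If $G$ has maximum degree $\Delta\ge1$, then $\chim(G)=O(\Delta^4\log^2p)\cdot p^{\lceil\Delta/2\rceil}$. Such a colouring can be found deterministically in time $p^{O(\Delta^2)}+\mathrm{poly}(|V(G)|,\log p)$.
\item[(ii)] If the underlying graph has an acyclic $a$-colouring, then $\chim(G)=O(a^{11}\log^2p)\cdot p^{\lceil\dens(G)\rceil}$.
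\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:minor}
Let $c(t)$ be the supremum of the densities of $K_t$-minor-free graphs, for $t\ge3$. The maximum oriented chromatic number of an orientation of such a graph lies between $2^{c(t)}$ and $t^{O(1)}2^{c(t)}$.
\end{corollary}

Thomason~\cite{Tho} proved that $c(t)=(0.319\ldots+o(1))\,t\sqrt{\ln t}$.

\paragraph{Comparison with previous results.}
For mixed graphs with fixed $p$, Das, Nandi and Sen~\cite{DNS} proved a lower bound of $p^{\Delta/2}$ and an upper bound of $p^{\Delta}$ times a polynomial in $\Delta$. Part (i) closes this exponential gap. Gu\'spiel and Gutowski~\cite{GG} obtained the factor $p^{\lceil\dens(G)\rceil}$ for edge-coloured graphs, but multiplied by a factor $a^{O(\dens(G))}$, which dominates when $p$ is fixed. Part (ii) replaces that factor by a polynomial. Some polynomial factor is necessary: graphs with an acyclic $a$-colouring have density at most $a-1$, and for $a\ge3$ their orientations can require $a2^{a-1}$ colours~\cite{Och}.

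\section{Further related work}

\paragraph{Oriented and mixed colouring.}
Raspaud and Sopena~\cite{RS} proved the upper bound $a2^{a-1}$ for graphs with an acyclic $a$-colouring. Their construction already recovers a direction by adding two bits, one from each end. It was extended by Alon and Marshall~\cite{AM} and by Ne\v{s}et\v{r}il and Raspaud~\cite{NR}. Bounds exponential in the degeneracy appear in~\cite{AS,CS}. The degeneracy of a regular graph is twice its density. The auxiliary colouring in our proof of Theorem~\ref{thm:general}(ii) follows~\cite{GG}.

\paragraph{Universal tournaments.}
If every component is a clique on $\Delta+1$ vertices, our problem asks for a tournament that contains all tournaments of that order. Moon~\cite{Moon} constructed one with $O(\Delta2^{\Delta/2})$ vertices. Alstrup, Kaplan, Thorup and Zwick~\cite{AKTZ} obtained $O(2^{\Delta/2})$, and Alon~\cite{Alon} obtained $(1+o(1))2^{\Delta/2}$. We borrow from~\cite{AKTZ} the idea of letting the index of a vertex encode its edges to a few special vertices. Our separate treatment of vertices with nearly equal neighbourhoods is in the spirit of Alon's separate treatment of highly symmetric graphs.

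\paragraph{Linear algebra.}
Storing a function as the solution of a random linear system is standard in retrieval data structures~\cite{DP}. Over a field, the list in Lemma~\ref{lem:long} is a lossless rank condenser~\cite{GR,FG} for matrices with few nonzero columns. Fixing coefficients one after another while preserving a rank condition is familiar from matrix completion and network coding~\cite{HKM}.

\section{Positive events and short lists of matrices}\label{sec:events}

We need only the following form of \cite[Theorem 5]{HKKO}, in which each event has to be met just once.

\begin{lemma}\label{lem:hit}
Suppose that each of at most $q$ events in a finite probability space fails with probability at most $\varepsilon$. If $q\varepsilon^{\ell}<1$, then some list of $\ell$ points of the space meets all the events.
\end{lemma}

\begin{proof}
Take $\ell$ independent samples and apply the union bound.
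\end{proof}

Let $\cN$ be a set of $r$ names, and let $k\ge1$ and $1\le D\le r$. A \emph{test} is a matrix $B\in\Z_p^{j\times\cN}$, with $1\le j\le k$, that has a right inverse and at most $D$ nonzero columns. Its positive event is the set of all $A\in\Z_p^{\cN\times k}$ for which $BA^{[j]}$ is invertible.

\begin{lemma}\label{lem:long}
Some list $\cL$ of $\ell=O\big(D\log p\,(k\log p+\log r)\big)$ matrices meets the positive events of all tests. It can be computed deterministically in time polynomial in $q=k\,r^Dp^{kD}$.
\end{lemma}

\begin{proof}
There are at most $q$ tests. Let $A$ be uniformly random. Since $B$ is surjective, $BA^{[j]}$ is a uniformly random $j\times j$ matrix. It is invertible exactly when it is invertible modulo every prime $\pi$ dividing $p$. These reductions are independent and uniform, so the positive event has probability
\[
\prod_{\pi\mid p}\prod_{i=1}^{j}(1-\pi^{-i})
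\ \ge\ \prod_{\pi\mid p}(1-\pi^{-1})\prod_{i\ge2}\zeta(i)^{-1}
\ \ge\ \frac{1}{e(1+\log p)}\ \ge\ \frac1{6\log p}.
\]
Here we used that $p$ has at most $\log p$ prime factors, that the $i$th smallest is at least $i+1$, and that $\sum_{i\ge2}(\zeta(i)-1)=1$. Apply Lemma~\ref{lem:hit} with $\varepsilon=1-1/(6\log p)$.

For the algorithm we use conditional expectations, as in \cite[Theorem 6]{HKKO}. Fix the entries of the $\ell$ matrices one by one, never increasing the conditional expectation of the number of missed events. This expectation starts below $1$. Each event involves at most $kD$ entries of each matrix, and the matrices are independent. Hence all conditional probabilities can be computed by enumeration within the stated time.
\end{proof}

The second kind of positive event is used only for Theorem~\ref{thm:main}. Let $F,H\subseteq\cN$ be disjoint, with $|H|=h$ and $|F|+h\le\Delta$, and let $\rho\in[h/3,2h/3]$ be an integer. Call $A\in\F_2^{\cN\times\Delta}$ \emph{balanced} for $(F,H,\rho)$ if the rows of $A^{[|F|+\rho]}$ satisfy
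\begin{equation}\label{eq:balanced}
\rank(F'\cup Y)\ \ge\ |F'|+\frac{\rho}{h}\,|Y|
\qquad\text{for all }F'\subseteq F\text{ and }Y\subseteq H.
\end{equation}

\begin{lemma}\label{lem:balanced}
If $h$ exceeds an absolute constant, then a uniformly random $A$ is balanced for $(F,H,\rho)$ with probability at least $1-2^{-h/20}$.
\end{lemma}

\begin{proof}
Deleting a row lowers the rank by at most one, so it suffices to consider $F'=F$. The rows in $F$ are dependent with probability less than $2^{-\rho}$. Suppose that they are independent. Modulo their span, the rows in $H$ are $h$ independent uniform vectors in $\F_2^\rho$. If \eqref{eq:balanced} fails, then some $y$ of these vectors lie in a subspace of dimension $i$, where $0\le i<\rho y/h$.

There are at most $4\cdot2^{i(\rho-i)}$ subspaces of dimension $i$. For fixed $i$ and $y$, the probability is therefore at most
\[
4\binom hy2^{-(\rho-i)(y-i)}.
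\]
We have $y-i>y/3$. Also, $\rho-i$ is a positive integer greater than $(h-y)/3$. Put $\mu=\max\{1,\min\{y,h-y\}\}$. Then
\[
(\rho-i)(y-i)\ge \frac{y\max\{1,h-y\}}9\ge\frac{\mu h}{18}
\qquad\text{and}\qquad \binom hy\le h^\mu .
\]
So the probability is at most $4(h2^{-h/18})^\mu\le4h2^{-h/18}$. There are at most $h^2$ pairs $(i,y)$, and $2^{-h/3}+4h^32^{-h/18}\le2^{-h/20}$ for large $h$.
\end{proof}

\section{Dimension reduction and lifting}\label{sec:lift}

Let $G=(V,E)$ be a graph with a map $\nu:V\to\cN$ under which every neighbourhood contains at most $D$ different names. For $v\in V$, define $T_v\in\Z_p^{E\times\cN}$ as follows. The row of an edge $vw$ is the unit vector of $\nu(w)$, and the row of an edge not incident with $v$ is zero. Thus $T_v$ lifts a function on names to a function on the edges at $v$. Let $\cL$ be the list from Lemma~\ref{lem:long}.

\begin{lemma}[Lifting]\label{lem:lift}
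Let $M$ be an invertible square matrix over $\Z_p$ with rows indexed by $E$, and let $W\subseteq V$. Suppose that $M$ has disjoint blocks of columns, one for each $v\in W$, and that the block of $v$ equals $T_vC_v$ for some $C_v\in\Z_p^{\cN\times j_v}$ with $j_v\le k$. Then there are matrices $A_v\in\cL$ such that replacing every block $T_vC_v$ by $T_vA_v^{[j_v]}$ leaves $M$ invertible.
\end{lemma}

\begin{proof}
We replace the blocks one at a time. Let $M$ be the current invertible matrix, let $v$ be the next vertex, and put $j=j_v$. If $j=0$, any $A_v$ will do.

Otherwise, let $P$ consist of the $j$ rows of $M^{-1}$ that correspond to the block of $v$, and put $B=PT_v$. Then $BC_v$ is the identity matrix. Moreover, $B$ has at most $D$ nonzero columns, because $T_v$ does. So $B$ is a test, and there is $A_v\in\cL$ for which $BA_v^{[j]}$ is invertible.

Let $M'$ be the matrix after the replacement. Outside the columns of the block of $v$, the matrix $M^{-1}M'$ agrees with the identity. Its diagonal block at $v$ is $BA_v^{[j]}$. Hence $\det M'=\det M\cdot\det(BA_v^{[j]})$ is a unit.
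\end{proof}

\begin{proposition}\label{prop:basic}
Let $G$ be a mixed graph, and suppose that $\nu$ is a proper colouring. Suppose also that the edges are assigned to their ends, at most $k$ to each vertex, so that whenever $vw$ is assigned to $v$, the vertex $w$ is the only neighbour of $v$ with name $\nu(w)$. Then $\chim(G)\le r\,|\cL|\,p^k$.
\end{proposition}

\begin{proof}
Start from the $E\times E$ identity matrix. Let the block of $v$ consist of the columns of the edges assigned to $v$. By hypothesis, the column of such an edge $vw$ is column $\nu(w)$ of $T_v$. So Lemma~\ref{lem:lift} applies with $W=V$.

The resulting matrix is invertible. Hence there are vectors $x_v\in\Z_p^{j_v}$, which we pad with zeros to length $k$, such that
\begin{equation}\label{eq:decode}
A_u[\nu(v)]\,x_u+A_v[\nu(u)]\,x_v=b(u,v)
\end{equation}
for every edge $uv$ with $\nu(u)<\nu(v)$, in a fixed order on $\cN$. Colour $v$ by the triple $(\nu(v),A_v,x_v)$. This colouring is proper, and \eqref{eq:decode} recovers the type of every edge.
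\end{proof}

\section{Applications}

\subsection{Mixed graphs and sparse classes}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
(i) Greedily give different names to vertices at distance at most two, using $r=\Delta^2+1$ names. Assign the edges by (T4), with $k=\lceil\Delta/2\rceil$. With $D=\Delta$ we have $|\cL|=O(\Delta^2\log^2p)$, and Proposition~\ref{prop:basic} gives the bound. The list is computed in time $p^{O(\Delta^2)}$. The assignment of edges can be found by a flow computation, and the remaining steps are linear algebra over $\Z_p$.

(ii) We may assume that $G$ has an edge. Put $k=\lceil\dens(G)\rceil$. Summing over the bichromatic forests of any subgraph shows that $k\le a-1$. Assign the edges by (T4), and use (T5) to take a star colouring with $a'\le2a^2$ colours.

Draw an auxiliary arc $w'\to w$ if $w$ and $w'$ are distinct, have the same star colour, and have a common neighbour $v$ to which $vw$ is assigned. In this situation $v$ is the centre of a bichromatic star, so it is the only neighbour of $w'$ in its colour class. Hence $w'$ has out-degree at most $(a'-1)k$. The auxiliary graph is therefore $2(a'-1)k$-degenerate, and it has a proper colouring with $2a'k$ colours.

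Name each vertex by its star colour together with its auxiliary colour. The hypothesis of Proposition~\ref{prop:basic} then holds with $D=r\le8a^5$, and $|\cL|=O(a^6\log^2p)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:minor}]
Every $K_t$-minor-free graph has an acyclic colouring with $O(t^2)$ colours~\cite{HOQRS}. Apply Theorem~\ref{thm:general}(ii) for the upper bound and Proposition~\ref{prop:lower} for the lower bound.
\end{proof}

\subsection{Oriented graphs of bounded degree}\label{sec:main}

From now on $p=2$. By Theorem~\ref{thm:general}, we may assume that $\Delta$ is sufficiently large. Put
\[
L=\lceil\log\Delta\rceil,\qquad R=\lceil\sqrt L\,\rceil,\qquad \eta=L^{-5},\qquad s=C_0R,
\]
where the absolute constant $C_0$ is fixed in Lemma~\ref{lem:loads}. Colours will be binary strings, and our goal is length at most $\Delta/2+O(R)$. Define
\[
S(u)=\{(v,b(u,v)):v\text{ is adjacent to }u\},\qquad
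\delta(u,u')=|S(u)\mathbin{\triangle}S(u')|.
\]
Distinct vertices $u,u'$ are \emph{near-twins} if $\delta(u,u')\le\Delta/L^2$. We first treat graphs with few near-twins.

\begin{proposition}\label{prop:twinfree}
Let $G$ be an oriented graph with all degrees in $[\Delta/2,\Delta]$, in which every vertex has fewer than $L^2$ near-twins. Let $J$ be any graph on $V(G)$ of maximum degree at most $\Delta^2$. Then $G$ has an oriented colouring that is also proper on $J$, in which the colour of each vertex $u$ is a string of length at most $d(u)/2+O(R)$.
\end{proposition}

Call two distinct vertices \emph{related} if they are at distance at most two in $G$ or are adjacent in $J$. Each vertex is related to at most $2\Delta^2$ others.

\paragraph{Choosing roles.}
Each vertex gets one of three roles: \emph{helper}, \emph{anchor} or \emph{ordinary}. Anchors will supply the names of the ordinary vertices, and helpers will even out the number of bits that they store. Each vertex $u$ also gets a \emph{side} $\tau(u)\in\{\pm1\}$ and a \emph{group} $g(u)\in[R]$.

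Let $N_o(v)$ be the set of ordinary neighbours of $v$, and let $h(v)$ be the number of its helper neighbours. An anchor \emph{serves} those of its ordinary neighbours that are on its own side. For an ordinary vertex $u$, let $\alpha_u$ be the number of adjacent anchors that serve $u$ minus the number that do not.

\begin{lemma}\label{lem:roles}
The roles, sides and groups can be chosen so that the following hold.
\begin{itemize}
\item[(a)] Every vertex $v$ has $\eta\Delta/4\le h(v)\le2\eta\Delta$, at most $2L^4$ anchor neighbours, and at most $2\Delta/R$ neighbours in each group.
\item[(b)] Every vertex $v$ has at most $(1-\eta)d(v)/2+\Delta^{2/3}$ ordinary neighbours on each side.
\item[(c)] If $u,u'$ are related and $|S(u)\setminus S(u')|\ge\Delta/(2L^2)$, then on each side there are at least $L^2/8$ anchors $v$ adjacent to $u$ with $(v,b(u,v))\notin S(u')$.
\item[(d)] Every vertex $v$ has $\big|\sum_{u\in N_o(v)}\alpha_u/h(u)\big|\le1$.
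\end{itemize}
\end{lemma}

\begin{proof}
Independently, make each vertex a helper with probability $\eta$, an anchor with probability $L^4/\Delta$, and ordinary otherwise. Choose sides and groups uniformly and independently. The count in (c) has mean at least $L^2/4$. By the Chernoff bound, each instance of (a), (b) or (c) fails with probability $e^{-\Omega(L^2)}$.

For (d), use the bad event that (a) holds at all neighbours of $v$ but (d) fails at $v$. Condition on all roles and groups and on the sides of the anchors, and suppose that (a) holds at these neighbours. Then $\alpha_u$ is a fixed multiple of $\tau(u)$. The sum in (d) thus has at most $\Delta$ independent symmetric terms, each of absolute value at most $8L^9/\Delta$. By Hoeffding's bound, the bad event has probability at most $2\exp(-\Delta/(128L^{18}))$.

Each bad event depends on the choices at $O(\Delta^2)$ vertices, and each vertex influences $O(\Delta^3)$ bad events. So (T1) applies.
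\end{proof}

\paragraph{Dimension reduction by names that encode edges.}
For an ordinary vertex $u$, let $U_u$ be the set of anchors that serve it, and put $j(u)=|U_u|\le2L^4$. Each anchor $v$ will store a vector $c_{v,t}\in\F_2^{2L^4}$ and a bit $m_{v,t}$ for every $t\in[L^2]$. For each $u$ and $t$, consider the following system in the unknown $y\in\F_2^{j(u)}$:
\begin{equation}\label{eq:name}
m_{v,t}+\sum_{i=1}^{j(u)}c_{v,t}(i)\,y(i)=b(u,v)\qquad(v\in U_u).
\end{equation}

\begin{lemma}\label{lem:names}
The anchors' data can be chosen so that the following hold.
\begin{itemize}
\item[(i)] For every ordinary $u$, the system \eqref{eq:name} has a solution for some $t$.
\item[(ii)] Let $u,u'$ be related ordinary vertices that are not near-twins, with $\tau(u)=\tau(u')$ and $j(u)=j(u')$. Then no pair $(t,y)$ solves the systems of both $u$ and $u'$.
\end{itemize}
\end{lemma}

\begin{proof}
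Choose the data uniformly and independently. A random square matrix over $\F_2$ is invertible with probability greater than $1/4$. So (i) fails at $u$ with probability at most $(3/4)^{L^2}$.

In (ii), we may assume by symmetry that $|S(u)\setminus S(u')|\ge\Delta/(2L^2)$. Lemma~\ref{lem:roles}(c) gives at least $L^2/8$ anchors $v\in U_u$ with $(v,b(u,v))\notin S(u')$. If one of them is adjacent to $u'$, then it serves $u'$ and $b(u',v)\ne b(u,v)$, so the two systems contradict each other. Otherwise $|U_u\cup U_{u'}|\ge j(u)+L^2/8$. Because of the random bits $m_{v,t}$, a fixed pair $(t,y)$ solves both systems with probability at most $2^{-|U_u\cup U_{u'}|}$. So (ii) fails for $u,u'$ with probability at most $L^22^{-L^2/8}$.

Each bad event shares an anchor with at most $\Delta^{O(1)}$ others, so (T1) applies.
\end{proof}

Fix a solution $(t_u,y_u)$ for every ordinary $u$. Properly colour the graph of near-twins with $L^2$ colours. The name $\nu(u)$ of an ordinary vertex lists its role, this colour, $\tau(u)$, $t_u$, $j(u)$ and $y_u$. It has $j(u)+O(\log L)$ bits. The name of any other vertex lists its role and its colour in a proper colouring of the graph of related pairs. It has $O(L)$ bits.

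By Lemma~\ref{lem:names}, \emph{related vertices have different names}. All names lie in a linearly ordered set $\cN$ of size $2^{4L^4}$ that depends only on $\Delta$.

\paragraph{Sharing the edges.}
Each ordinary vertex $u$ will store a sign vector $\sigma_u\in\{\pm1\}^R$. For adjacent ordinary vertices $u,w$, put
\[
f(u,w)=\pm\,\sigma_u(g(w))\,\sigma_w(g(u)),
\]
with the plus sign if $\nu(u)<\nu(w)$ and the minus sign otherwise. Then $f(u,w)=-f(w,u)$. Define
\[
z_u=\alpha_u+\sum_{w\in N_o(u)}f(u,w),\qquad
\theta_u=\frac12+\frac{s-z_u/2}{h(u)}.
\]
Split each edge $uw$ into two \emph{shares} with sum $1$, as follows.
\begin{center}
\begin{tabular}{lll}
$u$ & $w$ & share of $u$\\ \hline
ordinary & ordinary & $1$ if $f(u,w)=1$, otherwise $0$\\
ordinary & anchor & $1$ if $w$ serves $u$, otherwise $0$\\
ordinary & helper & $\theta_u$\\
helper & anchor & $1$\\
helper & helper & $1/2$\\
anchor & anchor & $1/2$
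\end{tabular}
\end{center}
The \emph{load} of a vertex is the sum of its shares.

\begin{lemma}\label{lem:loads}
The sign vectors can be chosen so that every ordinary vertex $u$ has $\theta_u\in[0.4,0.6]$ and load $d(u)/2+s$, every helper $v$ has load at most $d(v)/2-L^5$, and every anchor $v$ has load at most $d(v)/2-\eta\Delta/5$.
\end{lemma}

\begin{proof}
For any choice of signs, the load of an ordinary vertex $u$ is
\[
\frac{d(u)-h(u)+z_u}2+\theta_uh(u)=\frac{d(u)}2+s.
\]
By Lemma~\ref{lem:roles}(a) and (b), the load of an anchor $v$ is at most
\[
(1-\eta)d(v)/2+\Delta^{2/3}+L^4\le d(v)/2-\eta\Delta/5.
\]

Now choose all signs uniformly and independently. Given $\sigma_u$, the values $f(u,w)$ for $w\in N_o(u)$ are independent uniform signs. So their sum exceeds $\Delta^{2/3}$ in absolute value with probability at most $2\exp(-\Delta^{1/3}/2)$. If this does not happen, then $\theta_u=1/2+o(1)$.

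For a helper $v$, put
\[
Z_v=\sum_{u\in N_o(v)}\frac1{h(u)}\sum_{w\in N_o(u)}f(u,w).
\]
This is a quadratic form in the signs, with one monomial for each of at most $\Delta^2$ edges. By antisymmetry, each coefficient has absolute value $1/h(u)$ or $|1/h(u)-1/h(w)|$, and so at most $4/(\eta\Delta)$. A sign $\sigma_u(i)$ occurs only for edges from $u$ to group $i$, and so in at most $2\Delta/R$ monomials. The symmetric matrix $Q$ of the form has zero diagonal. Bounding its operator norm by the largest absolute row sum, we obtain
\[
\|Q\|_F^2\le 8/\eta^2,\qquad \|Q\|\le4/(\eta R).
\]
Since $R^2\ge L$, (T2) gives, for a large enough constant $C_0$,
\[
\Pr\big[|Z_v|>s/(6\eta)\big]\le2\exp\big(-c\min\{s^2/288,\ sR/24\}\big)\le\Delta^{-5}.
\]
Each of these bad events depends only on signs within distance two of its vertex, so it shares signs with $O(\Delta^4)$ others. By (T1), we can avoid all of them.

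A helper $v$ has at least $\Delta/3$ ordinary neighbours, so $\sum_{u\in N_o(v)}s/h(u)\ge s/(6\eta)$. By Lemma~\ref{lem:roles}(a) and (d), its load is at most
\[
\frac{d(v)}2+L^4-\sum_{u\in N_o(v)}\frac{s-z_u/2}{h(u)}
\le\frac{d(v)}2+L^4-\frac s{6\eta}+\frac12\Big(1+\frac s{6\eta}\Big)
\le\frac{d(v)}2-L^5.\qedhere
\]
\end{proof}

\paragraph{Positive events at ordinary vertices.}
The edges between anchors and the vertices they serve are already encoded by \eqref{eq:name}. Let $E'$ be the set of all other edges. An ordinary vertex is \emph{active} on an edge of $E'$ if its share is positive. Helpers and anchors are active on all their edges in $E'$. Note that no edge has two active ordinary ends.

There are at most $2^{9\Delta L^4}$ triples $(F,H,\rho)$ as in Lemma~\ref{lem:balanced}. If $|H|\ge\eta\Delta/4$, the corresponding positive event fails with probability at most $2^{-\Delta/(80L^5)}$. By Lemma~\ref{lem:hit}, some list $\cL'$ of $O(L^9)$ matrices contains a balanced matrix for each triple with $|H|\ge\eta\Delta/4$.

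For an ordinary $u$, let $F_u$ be the set of names of its ordinary neighbours $w$ with $f(u,w)=1$, and let $H_u$ be the set of names of its helper neighbours. Put $\rho_u=\lceil\theta_uh(u)\rceil$ and $k_u=|F_u|+\rho_u$. Choose $A_u\in\cL'$ balanced for $(F_u,H_u,\rho_u)$. The load of $u$ equals $j(u)+|F_u|+\theta_uh(u)$, so
\begin{equation}\label{eq:length}
j(u)+k_u\le d(u)/2+s+1.
\end{equation}
Let $M_u\in\F_2^{E'\times k_u}$ have row $A_u^{[k_u]}[\nu(w)]$ at every edge $uw$ on which $u$ is active, and zero rows elsewhere.

\paragraph{Lifting.}
We associate a matroid on $E'$ with each vertex. For an ordinary $u$, take the matroid of the rows of $M_u$. For any other vertex $v$, a set is independent if it consists of edges at $v$ and its size is at most the load of $v$ rounded up.

In each of these matroids, the rank of a set $Y\subseteq E'$ is at least the sum of the vertex's shares in $Y$. For ordinary vertices this is \eqref{eq:balanced}, and for the others it is immediate. The shares in $Y$ add up to $|Y|$. So (T3) partitions $E'$ into sets $I_v$, with $I_v$ independent in the matroid of $v$.

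Form a square matrix with rows indexed by $E'$ as follows. For each ordinary $u$, take $|I_u|$ columns of $M_u$ that form an invertible matrix on the rows $I_u$. For each other vertex $v$, take the unit columns of the edges in $I_v$. The columns of an ordinary $u$ vanish on $I_{u'}$ for every other ordinary $u'$, because $u'$ is active on those edges. So the matrix is block triangular with invertible diagonal blocks, and hence invertible.

Apply Lemma~\ref{lem:lift} to the graph $(V(G),E')$, with $D=k=\Delta$ and with $W$ the set of helpers and anchors. Their unit columns have the required form, because the neighbours of a vertex have different names. The list $\cL$ has length $O(\Delta^2)$. We obtain matrices $A_v\in\cL$ for $v\in W$, and the new system is again invertible.

Consequently there are vectors $x_u\in\F_2^{k_u}$ for ordinary $u$, zero in the unused coordinates, and $x_v\in\F_2^{|I_v|}$ for $v\in W$, such that
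\begin{equation}\label{eq:final}
\phi(u,w)+\phi(w,u)=b(u,w)\qquad\text{for all }uw\in E'\text{ with }\nu(u)<\nu(w).
\end{equation}
Here $\phi(u,w)=\sum_iA_u[\nu(w)](i)\,x_u(i)$ if $u$ is active on $uw$, and $\phi(u,w)=0$ otherwise.

\begin{proof}[Proof of Proposition~\ref{prop:twinfree}]
The colour of an ordinary vertex $u$ lists $\nu(u)$, $g(u)$, $\sigma_u$, the position of $A_u$ in $\cL'$, and $x_u$. By \eqref{eq:length}, its length is
\[
j(u)+k_u+R+O(\log L)\le d(u)/2+O(R).
\]
The colour of any other vertex $v$ lists $\nu(v)$, $\tau(v)$, the position of $A_v$ in $\cL$, the data $(c_{v,t},m_{v,t})_t$ if $v$ is an anchor, and $x_v$. The fields before $x_v$ take $O(L)$ bits for a helper and $O(L^6)$ bits for an anchor. By Lemma~\ref{lem:loads}, the total length is at most $d(v)/2$.

The strings can be parsed. Given the role, all fields have fixed lengths except $y_u$, whose length is recorded, and the last field. From the colours of two adjacent vertices we can tell whether one serves the other. If so, \eqref{eq:name} gives the direction of the edge. If not, we can tell which ends are active, and \eqref{eq:final} gives the direction. Vertices adjacent in $J$ have different names, and hence different colours.
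\end{proof}

\paragraph{Removing near-twins.}
Vertices with many near-twins are cheap to encode, because a neighbour can describe its edges to a whole cluster of them at once.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
Let $G$ be any oriented graph of maximum degree at most $\Delta$.

\smallskip\noindent\emph{Clusters.}
While some unclustered vertex $u$ has at least $L^2$ unclustered vertices $u'$ with $\delta(u,u')\le2\Delta/L^2$, counting $u$ itself, put exactly $L^2$ of them into a new cluster. Let $X$ be the union of the clusters. Any two members of a cluster have $\delta\le4\Delta/L^2$. Greedily give each cluster an index in $[L^2\Delta^2+1]$, so that two clusters containing vertices with a common neighbour get different indices.

For a cluster $K$, a vertex $w$ and a bit $\beta$, call $(K,\beta)$ a \emph{record} at $w$ if $(w,\beta)\in S(u)$ for more than half of the vertices $u\in K$. Each cluster has at most one record at $w$. We write a record in $3L$ bits, which hold the index of $K$, the bit $\beta$ and a continuation bit. Let $\kappa(w)$ be the total length of the records at $w$, and let $n_X(w)$ be the number of neighbours of $w$ in $X$. Then
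\[
\kappa(w)\le 3L\cdot\frac{2n_X(w)}{L^2}\le\frac{n_X(w)}4 .
\]
For $u\in K$, call $(w,\beta)\in S(u)$ an \emph{exception} of $u$ if $(K,\beta)$ is not a record at $w$. An exception lies in $S(u)\setminus S(u')$ for at least half of the vertices $u'\in K$. So $u$ has at most $8\Delta/L^2$ exceptions.

\smallskip\noindent\emph{The unclustered vertices.}
For $w\notin X$, put $\gamma(w)=\Delta-2\kappa(w)-d_{G-X}(w)$. Since $d_{G-X}(w)\le\Delta-n_X(w)$, we have $\gamma(w)\ge n_X(w)/2$. Define an oriented graph $G'$ on $(V(G)\setminus X)\times\F_2^\Delta$. It contains a copy of $G-X$ for each $z\in\F_2^\Delta$. It also contains an arbitrarily directed edge between $(w,z)$ and $(w,z+e_i)$ for each $i\le\gamma(w)$, where $e_i$ is the $i$th unit vector. The degree of $(w,z)$ is $\Delta-2\kappa(w)\in[\Delta/2,\Delta]$.

Vertices in different copies have at most two common neighbours, so they are not near-twins. For distinct vertices in the same copy,
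\[
\delta_{G'}\big((w,z),(w',z)\big)=\delta_{G-X}(w,w')+\gamma(w)+\gamma(w')\ \ge\ \tfrac12\,\delta_G(w,w').
\]
Since the clustering has stopped, every vertex of $G'$ has fewer than $L^2$ near-twins. Let $J$ join $(w,0)$ to $(w',0)$ whenever $w\ne w'$ have a common neighbour in $G$, and apply Proposition~\ref{prop:twinfree}.

The \emph{core} of $w\notin X$ is the bit $0$ followed by the colour of $(w,0)$. It has at most $\Delta/2-\kappa(w)+O(R)$ bits. The core of $w\in X$ is the bit $1$ followed by its colour in a proper $(\Delta^2+1)$-colouring of the square of $G$. The neighbours of any vertex of $G$ now have different cores.

\smallskip\noindent\emph{The clustered vertices.}
We shorten the cores by Reed--Solomon hashing, as in~\cite{KKN,HKKO}. Fix a prime $\pi\in(\Delta^3,2\Delta^3]$. Append a $1$ to each core, and read the result as the coefficient list of a polynomial of degree at most $\Delta$ over $\F_\pi$. Two different such polynomials agree at no more than $\Delta$ points. So for every $u\in X$ there is a point $\xi_u\in\F_\pi$ at which the polynomials of its neighbours take different values. We write an exception $(w,\beta)$ of $u$ as the value of the polynomial of $w$ at $\xi_u$, followed by $\beta$.

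\smallskip\noindent\emph{The colouring.}
Every colour begins with the records at the vertex, a terminating bit, and the core. For $w\notin X$ this is the whole colour, and it has at most $\Delta/2+O(R)$ bits. For $u\in X$ we append the index of its cluster, the point $\xi_u$ and its exceptions. The total is then at most $\Delta/4+O(\Delta/L)\le\Delta/2$ bits.

An edge with both ends outside $X$ is decoded from the two cores. For an edge $uw$ with $u\in X$, evaluate the polynomial of $w$ at $\xi_u$ and look for the value among the exceptions of $u$. If it is present, the accompanying bit is $b(u,w)$. Otherwise $b(u,w)$ is the bit in the unique record at $w$ that carries the index of the cluster of $u$.

There are fewer than $2^{i+1}$ strings of length at most $i$. Hence $\chi_o(G)\le2^{\Delta/2+O(R)}$.

\smallskip
Finally, suppose that every tournament on $\chi_o(\Delta)$ vertices failed to admit a homomorphism from some oriented graph of maximum degree at most $\Delta$. The disjoint union of these finitely many graphs would need more than $\chi_o(\Delta)$ colours, which is impossible. So a single tournament works for all of them.
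\end{proof}

\section{Lower bounds}\label{sec:lower}

The matching lower bounds come from a standard counting argument; see~\cite{Moon,KSZ,GG}. We include it for completeness.

\begin{proposition}\label{prop:lower}
For every nonempty graph $H$, there is an $(m,n)$-mixed graph $G$ whose underlying graph is a disjoint union of copies of $H$ and which has $\chim(G)\ge p^{|E(H)|/|V(H)|}$.
\end{proposition}

\begin{proof}
Take one copy of $H$ for each of the $p^{|E(H)|}$ ways to assign types to its edges. In a valid colouring with $N$ colours, the colours on a copy determine all its types. So different copies are coloured differently, and $N^{|V(H)|}\ge p^{|E(H)|}$.
\end{proof}

Taking $H=K_{\Delta+1}$ gives the lower bound in Theorem~\ref{thm:main}, and shows that $p^{\Delta/2}$ colours can be necessary in Theorem~\ref{thm:general}(i). Taking $K_t$-minor-free graphs $H$ with $|E(H)|/|V(H)|$ tending to $c(t)$ gives the lower bound in Corollary~\ref{cor:minor}.

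\end{document}
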